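# Long-time derivation of Boltzmann's equation without Gaussian or pointwise bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Boltzmann's equation from deterministic hard sphere dynamics in $\mathbb R^d$, $d\ge2$, on every time interval on which the solution satisfies one scaling-invariant integrability condition. The initial density is assumed positive almost everywhere, and neither the data nor the time need be small. The theorem covers solutions in weighted $L^2_vH^\alpha_x$ spaces with $\alpha>\frac{d-1}2$, whose spatial density can be unbounded. It also covers bounded solutions with polynomial velocity tails, of any order greater than $8$ when $d=3$. The proof uses no hierarchy or cumulant expansion. It rests on the conditional law of a few particles given all the others.

## 1. Introduction

A gas of hard spheres of diameter $\varepsilon$, with about $\varepsilon^{1-d}$ particles per unit volume, is expected to obey Boltzmann's equation as $\varepsilon\to0$. For a density $f(t,x,v)\ge0$ with $x,v\in\mathbb R^d$, the Cauchy problem reads
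$$(\partial_t+v\cdot\nabla_x)f=Q(f,f):=Q^+(f,f)-\nu_ff,\qquad f(0)=f_0,\tag{1.1}$$
where
$$Q^+(g,h)(v)=\int_{\mathbb R^d}\!\int_{\mathbb S^{d-1}}((v-w)\cdot\sigma)_+\,g(v')h(w')\,d\sigma\,dw,\qquad \nu_g(v)=c_d\int|v-w|\,g(w)\,dw.$$
Here $c_d$ is the volume of the unit ball of $\mathbb R^{d-1}$, and the collision rule is
$$v'=v-((v-w)\cdot\sigma)\sigma,\qquad w'=w+((v-w)\cdot\sigma)\sigma .$$

Lanford [La] justified the limit for a fraction of the mean free time; see also [GST], and [IP] for a rare cloud in vacuum. Deng, Hani and Ma [DHM1] removed the restriction on time. They obtain a power rate of convergence as long as $f\le Ae^{-\beta|v|^2}$, under spatially summable Gaussian bounds on $f_0$ and $\nabla_xf_0$. See [BGSS2] for an exposition, [DHM2] for the torus, and [DJW, OAI] for short-range potentials. It is remarked in [DHM1] that other well-posedness classes should in principle be admissible, but we know of no derivation for large data and long times without a pointwise Gaussian bound. For short times, Qi [Qi] recently treated unbounded data on the torus with $\int e^{\beta|v|^2}\sup_xf_0\,dv<\infty$.

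The Cauchy theory reaches much further. Chen, Denlinger and Pavlović [CDP] solved (1.1) in weighted $L^2_vH^\alpha_x$ spaces with $\alpha>\frac{d-1}2$, where even the spatial density may be unbounded. They named the derivation from particles as a goal of their theory and left it open.

We prove the derivation on the whole interval on which $f$ has *finite optical depth* (Definition 2.2). This condition asks that a weighted density, computed for a linear equation associated with $f$, belong to $L^1_tL^\infty_x$. It holds in the class of [CDP] and for polynomial tails.

The idea is the following. Cut time into short steps. Within a step, the difficulty is to prevent a small set of badly behaved particles from hitting the others too often. Earlier collisions have correlated the gas, so these particles might in effect aim. We do not analyze their recollisions. We show instead that a typical cluster cannot be aimed at, even by paths chosen with exact knowledge of all other particles.

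By Liouville's theorem, the conditional law of the cluster is a ratio of products of $f_0$, taken over the particles whose *past* changes when the cluster is inserted. We prove inductively that there are boundedly many such particles, so the ratio is essentially a local function of the initial data. Local functions average out over the trajectories through a point, simultaneously for all points. The resulting estimate (Lemma 4.6) controls both the forward dynamics and the effect of an insertion during the next step.

Several ingredients are borrowed. Time layering is used in [DHM1], and the coagulation of collision clusters is studied in [PSW, BGSS1]. Lemma 2.1 is the identity of Georgii, Nguyen and Zessin [Ge, NZ]. Passing from a lower bound to convergence by means of the total mass appears in [MT]. Local approximation through chains of decreasing times is familiar from sequential packing [PY]. The recursion in Lemma 4.4 is in the spirit of [We], and the exchange argument of Appendix B is of Efron–Stein type [ES].

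**Organization of the paper.** Section 2 states the results. Section 3 introduces collision trees and local functions, whose properties are proved in the appendices. Section 4 contains the induction step. Sections 5 and 6 deduce the two theorems.

## 2. Main Results

### 2.1. Notation and preliminaries

Write $z=(x,v)$, $m(z)=\langle v\rangle^2=1+|v|^2$ and $\mu=\varepsilon^{1-d}$. A *configuration* is a finite set of particles whose positions are more than $\varepsilon$ apart. Its *weight* $m(\omega)=\sum_{z\in\omega}m(z)$ is conserved by the hard sphere flow. The flow is defined almost everywhere and preserves Lebesgue measure [Al]. The number of collisions among $n$ spheres is bounded in terms of $n$ [BFK]. The *isolated evolution* of a configuration is its evolution without other particles. Two paths *touch* if at some time they are within distance $\varepsilon$.

The initial configuration $\omega_0$ has the grand canonical density
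$$W_0(\omega)=\mathcal Z^{-1}\prod_{z\in\omega}f_0(z)\qquad\text{with respect to}\qquad\sum_{n\ge0}\frac{\mu^n}{n!}\,dz_1\cdots dz_n .$$
Let $\omega_t$ be its evolution and $W_t$ the density of $\omega_t$. Densities vanish on overlapping sets of particles. The correlation functions are
$$F_n^\varepsilon(t,z_1,\dots,z_n)=\sum_{p\ge0}\frac{\mu^p}{p!}\int W_t(z_1,\dots,z_{n+p})\,dz_{n+1}\cdots dz_{n+p}.$$
On $n$-tuples $Y$ we use the measure $\mathrm DY=\mu^{n-1}dz_1\cdots dz_n/n!$, summed over $n\ge1$.

Constants $C_d$ depend only on $d$. Constants in $O(\cdot)$ may depend on parameters already fixed, but not on $\varepsilon$.

### 2.2. Warm-up: conditional intensities

Assume $f_0>0$ almost everywhere. Then $W_t>0$ for almost every configuration, and we may define
$$\lambda_t(Y,\omega)=\frac{W_t(\omega\cup Y)}{W_t(\omega)} .$$

**Lemma 2.1.** *For every measurable $\Phi\ge0$,*
$$\mathbb E\sum_{\emptyset\ne C\subset\omega_t}\Phi(C,\omega_t\setminus C)=\mu\,\mathbb E\int\Phi(Y,\omega_t)\,\lambda_t(Y,\omega_t)\,\mathrm DY.\tag{2.1}$$
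*In particular $F_n^\varepsilon(t,Y)=\mathbb E\lambda_t(Y,\omega_t)$.*

*Proof.* By symmetry, both sides equal $\sum_{n\ge1,\,p\ge0}\frac{\mu^{n+p}}{n!\,p!}\int\Phi(Y,\omega)W_t(\omega\cup Y)$, the integral being over $n$-tuples $Y$ and $p$-tuples $\omega$. ∎

### 2.3. The main result for the hard sphere gas

Put $\mathcal D=\partial_t+v\cdot\nabla_x+\nu_f$. Equations and inequalities involving $\mathcal D$ are understood in Duhamel form, between any two times. A *solution* is a function $f\ge0$ with $\mathcal Df=Q^+(f,f)$ and $\sup_t\int mf(t)\,dz<\infty$.

**Definition 2.2.** A solution has *finite optical depth* on $[0,T]$ if $[0,T]$ is a finite union of closed intervals, on each of which there is a function $G\ge mf$ with
$$\mathcal DG\ge Q^+(G,f)+Q^+(f,G),\qquad k(t):=\Big\|\int\langle v\rangle G(t,x,v)\,dv\Big\|_{L^\infty_x}\in L^1_t .\tag{2.2}$$

The quantity $\int k\,dt$ is invariant under the scaling $f\mapsto Rf(Rt,Rx,v)$ of (1.1). Since $|v-w|\le\langle v\rangle\langle w\rangle$, we have $\nu_f\le\nu_G\le c_dk\langle v\rangle$, and $m\nu_ff$ is integrable in $(t,x,v)$. Hence $f$ conserves mass and energy.

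**Theorem 2.3.** *Let $d\ge2$ and $T>0$. Let $f$ be a solution of (1.1) with finite optical depth on $[0,T]$, and assume $f_0>0$ almost everywhere. Then for every $t\in[0,T]$ and $n\ge1$,*
$$\lim_{\varepsilon\to0}\big\|F_n^\varepsilon(t)-f(t)^{\otimes n}\big\|_{L^1(\mathbb R^{2dn})}=0 .$$

The cases $n=1,2$ imply that the empirical measure $\mu^{-1}\sum_{z\in\omega_t}\delta_z$ converges to $f(t)$ in probability.

### 2.4. The main result for Sobolev data and polynomial tails

Fix $\alpha>\frac{d-1}2$, $\beta>d$ and $1<\gamma\le2$. The norms used for hard spheres in [CDP] are
$$\|g\|_\kappa=\big\|\langle2v\rangle^\beta e^{\kappa\langle2v\rangle^\gamma}(1-\Delta_x)^{\alpha/2}g\big\|_{L^2_{x,v}} .$$

**Theorem 2.4.** *There is $q_d$, with $q_3=8$, such that a solution on $[0,T]$ has finite optical depth in either of the following cases:*

*(a) for some $\kappa>0$, $\|f(t)\|_\kappa\in L^\infty(0,T)$ and $\|Q(f,f)(t)\|_\kappa\in L^1(0,T)$;*

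*(b) $f\le A\langle v\rangle^{-q}$ on $[0,T]$, for some $A<\infty$ and $q>q_d$.*

*In both cases the conclusion of Theorem 2.3 holds on all of $[0,T]$, provided $f_0>0$ almost everywhere.*

**Remark.** Case (a) is the existence and uniqueness class of [CDP], restricted to nonnegative solutions of finite mass and energy. Case (b) requires no derivative of the data. Unlike [DHM1], we obtain no rate, and we cannot allow $f_0$ to vanish on a set of positive measure. Positivity is needed in Lemma 2.1 and Lemma 4.3(c).

## 3. Collision trees and local functions

### 3.1. Trees

Fix $[a,b]$ inside one of the intervals of Definition 2.2, with $\int_a^bk\le\delta$. The constant $\delta$ will be small depending only on $d$; in particular $c_d\delta\le\frac12$.

A *tree* $\theta$ with $n$ particles consists of a point $x$, velocities $v_1,\dots,v_n$, times $a<s_1<\dots<s_{n-1}<b$, unit vectors $\sigma_l$, and pairs $i_l<j_l$ forming a tree on $\{1,\dots,n\}$. For each $\varepsilon\ge0$ it determines paths $z_i^\varepsilon(s)$ on $[a,b]$. The velocities start from the $v_i$, and at time $s_l$ the pair $i_l,j_l$ collides with direction $\sigma_l$. The positions are fixed by
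$$x_1^\varepsilon(a)=x,\qquad x_{j_l}^\varepsilon(s_l)=x_{i_l}^\varepsilon(s_l)+\varepsilon\sigma_l .$$
Thus $x_i^\varepsilon-x_i^0$ is independent of $s$ and $x$, and has size at most $n\varepsilon$. Put $Y^\varepsilon(\theta)=(z_i^\varepsilon(a))_i$ and $m(\theta)=m(Y^\varepsilon(\theta))$. Using incoming velocities, define
$$d\theta=\frac1{n!}\,dx\,dv_1\cdots dv_n\prod_l((v_{i_l}-v_{j_l})\cdot\sigma_l)_+\,ds_l\,d\sigma_l,$$
summed over $n$ and the pairs. For $r\in[a,b]$ let
$$h_r(\theta)=\mathbf 1_{\{\text{all }s_l<r\}}\prod_if(a,z_i^0(a))\,\exp\Big(-\sum_i\int_a^r\nu_f(s,z_i^0(s))\,ds\Big).$$
Call $\theta$ *realized* if its paths $z_i^\varepsilon$ form a hard sphere evolution.

**Lemma 3.1.** *(a) Almost every tree is realized for all small $\varepsilon$. On realized trees, $Y^\varepsilon$ is injective and carries $d\theta$ to $\mathrm DY$. In a bounded set of tuples, the other configurations with a connected collision graph on $[a,b]$ have measure $o(1)$.*

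*(b) For $a\le s\le r\le b$,*
$$\int\sum_i\delta_{z_i^0(r)}\,h_r\,d\theta=f(r),\qquad\int m(\theta)\sum_i\delta_{z_i^0(s)}\,h_r\,d\theta\le2G(s).\tag{3.1}$$
*Moreover $e_\ell:=\sup_r\int_{m>\ell}mh_r\,d\theta\to0$ as $\ell\to\infty$.*

The proof is in Appendix A.

Given $\ell$, we write $\tilde h_r$ for a function obtained by truncating $h_r\mathbf 1_{m\le\ell}$ to a bounded function of bounded support and then mollifying in $x$. It can be taken arbitrarily close to $h_r\mathbf 1_{m\le\ell}$ in $L^1$. It is Lipschitz in $x$, so (3.1) gives the pointwise bound
$$\int m(\theta)\sum_i\langle v_i(s)\rangle\,\delta_{x_i^\varepsilon(s)}\,\tilde h_r\,d\theta\le2k(s)+O(\varepsilon),\qquad s\le r.\tag{3.2}$$

### 3.2. Connected sets of lines

A *line* is a free trajectory $s\mapsto x+sv$ on $[0,T]$, identified with $(x,v)$. We identify a particle at a given time with the line through it. This preserves Lebesgue measure.

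If two lines with different velocities are at distance exactly $\varepsilon$ at some time, the collision rule at that time produces two more lines. We allow this for both incoming and outgoing contacts. Let $A^{[L]}$ be the set of lines obtained from $A$ in at most $L$ rounds of this operation. Its size and speeds are bounded in terms of $L$ and those of $A$. By [BFK], the forward or backward evolution of a bounded number of spheres uses only lines of $A^{[L]}$ with bounded $L$. The same holds if spheres are added or deleted boundedly many times.

Disjoint sets $A,A'$ are *linked at time $s$* if a line of $A^{[L]}$ touches a line of $A'^{[L]}$ at time $s$. A set is *$L$-connected* if it has at most $L$ elements and can be assembled from singletons by repeatedly uniting two linked sets. For unlinked sets, $(A\cup A')^{[L]}=A^{[L]}\cup A'^{[L]}$. So it is equivalent to require that there be no partition into two unlinked parts. In particular, two $L$-connected sets that intersect or are linked have a $2L$-connected union.

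Since $\lambda_0(z,\omega)\le f_0(z)$, we can couple $\omega_0$ with a Poisson process $\Pi\supset\omega_0$ of intensity $\mu f_0$ [GK]. Let $\Pi^*$ be an independent Poisson process of *test lines*, with constant intensity $\mu$. Set
$$\Pi_L=\{z\in\Pi:|z|\le L,\ f_0(z)\le L\},\qquad\Pi_L^*=\{z\in\Pi^*:|z|\le L\}.$$

Let $Y$ be a bounded tuple of lines and $V\subset[0,T]$ a set of times, called a *window*. A set $A\subset\Pi_L$ with $|A|\le L$ is *attached to $Y$ in $V$* if it splits into $L$-connected pieces $A_1,A_2,\dots$, where each $A_i$ is linked with $Y\cup A_1\cup\dots\cup A_{i-1}$ at a time in $V$. The union of two attached sets is attached, for a larger $L$: use its connected components as pieces, in order of first appearance.

All our volume estimates come from Galilean invariance. Move a set $A$ rigidly by $x(s)\mapsto x(s)+\xi+sw$, with $w$ bounded; then $A^{[L]}$ moves with it. Requiring one of its lines to be within $O(\varepsilon)$ of a given point at a given time confines $\xi$ to measure $O(\varepsilon^d)$. Two such requirements, at times at least $\tau$ apart, confine $(\xi,w)$ to measure
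$$O(\tau^{-d}\varepsilon^{2d}).\tag{3.3}$$
Covering paths by boxes of size $\varepsilon$ in space and time gives:

- **(V1)** Touching a given Lipschitz path $y$ during an interval $I$ confines $\xi$ to measure $O(\mu^{-1})\big(\varepsilon+\int_I\langle\dot y\rangle\big)$.
- **(V2)** Two links with given sets, at times at least $\tau$ apart, confine $(\xi,w)$ to measure $O(\tau^{-d}\mu^{-2})$.

Now integrate out, in reverse order, the unions that assemble a connected set. Each gives a factor $O(\mu^{-1})$. With Mecke's formula for Poisson processes we obtain:

- **(V3)** Bounded $L$-connected tuples have $\mathrm DY$-measure $O(1)$. Those with a line of $Y^{[L]}$ in a given set $Z\subset\mathbb R^{2d}$ have measure $O(|Z|)$.
- **(V4)** If $\deg z$ counts the $L$-connected subsets of $\Pi_L\cup\Pi_L^*$ containing $z$, then $\mathbb E\sum_z(\deg z)^2=O(\mu)$.
- **(V5)** Fix $Y$ and an interval $I$. The probability that a connected subset of $\Pi_L$ is linked during $I$ with the union of $Y$ and some attached set is $O(|I|+\varepsilon)$.

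### 3.3. Local functions

Let $N_{L,V}(Y,\Pi)$ be the union of the sets attached to $Y$ in $V$. A function $u(Y,\Pi)$ is *local with window $V$* if it depends only on $Y$ and $N_{L,V}(Y,\Pi)$. The function may depend on $\varepsilon$, but $L$ may not. For functions of a point $z\in\Pi$ we take $Y=\{z\}$, the process $\Pi\setminus\{z\}$, and $V=[0,T]$.

Locality is preserved by bounded explorations. Suppose an algorithm starts from $Y$ and runs for boundedly many stages. At each stage it inspects the connected sets that meet those already found, or are linked with them and $Y$ at a time in $V$, and it reads local functions at their points. Then its output is local with window $V$.

Statements *in measure* refer to bounded sets of $Y$ or $\theta$, times the probability space. A function is *almost local* if, for each $\eta>0$, it equals a local function outside a set of measure $\eta$ for all small $\varepsilon$.

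**Lemma 3.2.** *In (a) and (b), let $Y=(z_1,\dots,z_n)$ carry either Lebesgue measure, or $\mathrm DY$ restricted to tuples that are $L$-connected by links at times $\ge a$.*

*(a) Outside a set of measure $o(1)$, the following holds. If $i\ne j$, and $A,A'$ are attached in $[0,a]$ to $z_i,z_j$ respectively, then $\{z_i\}\cup A$ and $\{z_j\}\cup A'$ are disjoint and are not linked in $[0,a]$.*

*(b) Let $u$ be bounded and local with window $[0,a]$. Let $u_1,\dots,u_p$ be bounded and local, their windows being non-overlapping subintervals of $[a,T]$. Then, in measure,*
$$\mathbb E\Big[\prod_iu(z_i)\prod_lu_l(Y)\Big]-\prod_i\mathbb Eu(z_i)\prod_l\mathbb Eu_l(Y)\to0 .$$

*(c) Let $u$ be bounded and local, with window at distance at least $\tau$ from $s_0$. Let $\mathcal P$ be a bounded set of $L$-connected tuples, each having a line of $Y^{[L]}$ within $L\varepsilon$ of a point $y$ at time $s_0$. For every integer $q\ge1$,*
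$$\mathbb E\Big|\varepsilon^{-d}\int_{\mathcal P}(u-\mathbb Eu)\,\mathrm DY\Big|^{2q}=O(\mu^{-q}),$$
*uniformly in $s_0$, $y$ and the window.*

The proof is in Appendix B.

## 4. The key proposition

### 4.1. Statement

Fix times $0=t_0<t_1<\dots$ such that each *step* $[t_i,t_{i+1}]$ is an interval as in Section 3.1. The *clusters* of a step are the connected components of the collisions during that step. We label particles by their initial lines. The phrase "all but $\eta\mu$" means that the expected number of exceptions is at most $\eta\mu$ for all small $\varepsilon$.

The *history* at time $t_j$ of a set $S_j$ of labels is the nested family $S_j\subset S_{j-1}\subset\dots\subset S_0$, where $S_i$ is the union of the clusters of $[t_i,t_{i+1}]$ that meet $S_{i+1}$. The history determines the trajectories of $S_i$ in that step, by isolated evolution. A label is *$L$-regular* if its history satisfies $|S_0|\le L$ and $S_0\subset\Pi_L$. Then $S_0$ is $L'$-connected, with $L'$ depending on $L$.

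**The backward procedure.** Suppose we modify $\omega_{t_j}$ by replacing the particles with labels in $D$ by a set $Y$ of lines. The past of the modified configuration is computed by treating the steps in reverse order. In each step:

1. Add to $D$, and to $Y$, the other members of the clusters that meet $D$.
2. Run $Y$ backward in isolation. Whenever it touches a particle outside $D$, add the cluster of that particle to $D$ and to $Y$. We call this an *absorption*.

The procedure stops if it meets an overlap or a singular collision. Otherwise it ends with sets $D_0,Y_0$, and the modified configuration comes from the initial configuration $(\omega_0\setminus D_0)\cup Y_0$. Liouville's theorem gives
$$\frac{W_{t_j}(\text{modified configuration})}{W_{t_j}(\omega_{t_j})}=\frac{\prod_{z\in Y_0}f_0(z)}{\prod_{z\in D_0}f_0(z)} .\tag{4.1}$$
Stopping has probability zero when we only delete particles, or only insert Lebesgue-typical lines that overlap nothing.

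An *$L$-seed* at time $t_j$ is an $L$-connected set $S$ of lines, each belonging to $\Pi_L^*$ or passing through an $L$-regular particle of $\omega_{t_j}$. Let $S^g$ denote its gas particles. The test lines of $S$ and the history of $S^g$ form an $L'$-connected subset of $\Pi_{L'}\cup\Pi^*_{L'}$, and each such subset comes from boundedly many seeds.

The induction hypothesis at time $t_j$ has four parts.

- **(H1)** $F_1^\varepsilon(t_j)\to f(t_j)$ in $L^1$.
- **(H2)** In each earlier step, $\lim_{\ell\to\infty}\limsup_\varepsilon\mu^{-1}\mathbb E\sum_{C:\,m(C)>\ell}m(C)=0$, the sum being over clusters.
- **(H3)** For every $\eta$, some local function gives the correct history for all but $\eta\mu$ points of $\Pi$. Points of $\Pi\setminus\omega_0$ count as exceptions.
- **(H4)** For every $L,\eta$ there is $n$ such that, for all but $\eta\mu$ of the $L$-seeds $S$, every backward procedure started from $D=S^g$ and $Y\subset S^{[L]}$ makes at most $n$ absorptions.

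**Proposition 4.1.** *If (H1)–(H4) hold at $t_j$ along a sequence $\varepsilon\to0$, then they hold at $t_{j+1}$ along a subsequence.*

The proof occupies the rest of this section. Write $a=t_j$, $b=t_{j+1}$, $\omega=\omega_a$ and $\lambda=\lambda_a$.

### 4.2. Exceptional particles

Under (H2), for every $\eta$ there is $L$ such that all but $\eta\mu$ labels are $L$-regular. This is clear at time zero. In each step, a label becomes $\ell L$-regular unless its cluster has weight greater than $\ell$ or contains a label that was not $L$-regular.

**Lemma 4.2.** *Assume only (H2), at a time $t_j$.*

*(a) For every $L,\eta$ there is $\eta'>0$ with the following property. Let $X\subset\Pi$ be any random set with $\mathbb E|X|\le\eta'\mu$. Then all but $\eta\mu$ of the $L$-connected sets $A\subset\Pi_L\cup\Pi_L^*$ are disjoint from $X$ and have no line of $A^{[L]}$ touching a trajectory of $X$ during $[0,t_j]$.*

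*(b) For every $L,n,\eta$ there is $L'$ such that the following holds for all but $\eta\mu$ of the $L$-seeds. In each procedure of (H4), the particles touched in the first $n$ absorptions are $L'$-regular. Their histories, the history of $S^g$ and the test lines form an $L'$-connected set $A$. All paths of the procedure before the next absorption consist of lines of $A^{[L']}$.*

*Proof.* (a) Let $(S_i)$ be the history of $X\cap\omega_0$. In each step,
$$m(S_i)\le\ell|S_{i+1}|+\sum_{m(C)>\ell}m(C).$$
Given $\rho>0$, (H2) therefore lets us choose $\eta'\le\rho^2$ so that $\mathbb Em(S_0)\le\rho^2\mu$.

Discard the sets $A$ that meet $S_0\cup X$ or contain a point of degree greater than $\Delta$. Also discard all sets on the event $m(S_0)>\rho\mu$. By (V4) and the Cauchy–Schwarz inequality, this costs at most $\eta\mu/2$ if $\Delta$ is large and $\rho$ is small.

If more than $\eta\mu/4$ of the remaining sets touch the trajectories, we can choose $p=\lceil\eta\mu/(4L\Delta)\rceil$ disjoint ones. These trajectories are determined by the set $S_0$ and one of at most $(j+1)^{|S_0|}$ nested structures on it. By (V1), the connected sets touching them have total intensity $O(\rho\mu)$. Mecke's formula bounds the probability that such a choice exists by
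$$\sum_{q\le\rho\mu}\frac{\big((j+1)\mu\|f_0\|_1\big)^q}{q!}\cdot\frac{O(\rho\mu)^p}{p!}\le e^{O(\rho\log(1/\rho))\mu}\,O(\rho\Delta/\eta)^p .$$
For small $\rho$ this tends to zero. By (V4), an event of vanishing probability contributes $o(\mu)$ sets.

(b) Use induction on $n$. Once the first $n-1$ touched particles are regular, the paths are derived from a connected set of bounded complexity. Apply (a) to these sets, with $X$ the labels that are not $L'$-regular and $L'$ large. Then enlarge $L'$ to include the new history. ∎

### 4.3. The conditional intensity at time $a$

Put $\lambda^K=\min(\lambda,K)$.

**Lemma 4.3.** *Assume (H1)–(H4) at time $a$.*

*(a) $\lambda(z,\omega)$ is almost local. The local approximations can be given windows $[0,a-\tau]$, with $\tau>0$ depending on the tolerance.*

*(b) For $Y$ as in Lemma 3.2(a), $\lambda(Y,\omega)=\prod_i\lambda(z_i,\omega)$ outside a set of measure $o(1)$.*

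*(c) For every $L,\eta$ there is $K$ such that $\lambda(S^g,\omega\setminus S^g)\le K$ for all but $\eta\mu$ of the $L$-seeds.*

*(d) $\lim_{K\to\infty}\limsup_\varepsilon\|\mathbb E\lambda^K(\cdot,\omega)-f(a)\|_{L^1}=0$.*

*Proof.* (a) Apply (H4) and Lemma 4.2(b) to seeds consisting of one test line $z$. Overlap at time $a$ has measure $O(\mu\varepsilon^d)$. So, outside a set of small measure, inserting $z$ causes at most $n$ absorptions, all of $L'$-regular particles. Their histories are attached to $z$ in $[0,a]$.

Now take the local function of (H3), with a tolerance chosen after $L'$. Discard its output unless it has the form of an $L'$-regular history. Run the procedure for at most $n$ absorptions, using the trajectories and clusters so obtained, and evaluate (4.1). This defines a local function with window $[0,a]$.

It agrees with $\lambda(z,\omega)$ unless a misidentified label lies in a connected set with $z$. The complexity of that set depends only on $n$ and $L'$, so Lemma 4.2(a) makes this event small. Finally, by (V5), shrinking the window to $[0,a-\tau]$ changes the function on a set of measure $O(\tau+\varepsilon)$.

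(b) By (V3), the description in (a) applies to every $z_i$, outside a set of arbitrarily small measure. By Lemma 3.2(a), the $n$ procedures involve disjoint labels and their paths do not touch. Their union is therefore the procedure for $Y$, and (4.1) factorizes.

(c) Apply (H4) and Lemma 4.2(b) with $Y=\emptyset$. For all but $\eta\mu/2$ seeds, $D_0\subset A\cap\Pi_{L'}$ and $Y_0\subset A^{[L']}$, where $A$ is $L'$-connected. By (4.1),
$$\lambda(S^g,\omega\setminus S^g)=\prod_{D_0}f_0\Big/\prod_{Y_0}f_0 .$$
The numerator is bounded. The lines of $Y_0$ lie in a fixed ball. Since $f_0>0$ almost everywhere, the part of this ball where $f_0<\rho$ has measure tending to zero with $\rho$. By (V3), the denominator is bounded below for all but $\eta\mu/2$ further seeds.

(d) By (2.1),
$$\mu\int\mathbb E(\lambda-\lambda^K)\,dz\le\mathbb E\,\#\{z\in\omega:\lambda(z,\omega\setminus\{z\})>K\}.$$
Apply (c) to singletons, and use $\mathbb E\lambda=F_1^\varepsilon(a)$ and (H1). ∎

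### 4.4. The truncated dynamics is almost local

Fix an integer $\ell$. The *truncated dynamics* $\Psi(\omega)$ on $[a,b]$ is the hard sphere dynamics with two changes. Particles of weight greater than $\ell$ are removed at time $a$. When two clusters formed since time $a$ touch and their total weight exceeds $\ell$, both are removed. The clusters that survive to time $b$ are called *blocks*.

A *candidate* is a configuration of weight at most $\ell$ whose isolated evolution on $[a,b]$ has a connected collision graph. A candidate $C$ is a block of the configuration $\omega\cup C$ exactly when its isolated evolution touches no particle present in $\Psi(\omega)$. In that case its presence does not affect the other particles.

**Lemma 4.4.** *Along a subsequence, for every $\ell,\eta$ some local function gives the trajectory under $\Psi(\omega)$, and the block if there is one, of all but $\eta\mu$ labels.*

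*Proof.* Let $\omega^L$ consist of the $L$-regular particles of $\omega$. A *chain of length $p$* is a sequence of disjoint candidates $C_0,\dots,C_p$ such that the isolated evolutions of $C_{i-1}$ and $C_i$ first touch at a time $s_i$, with $s_1>\dots>s_p$.

*Counting chains.* We claim that, for every $L$,
$$\limsup_\varepsilon\mu^{-1}\mathbb E\,\#\{\text{chains of length }p\text{ in }\omega^L\}\le e^\ell\|f_0\|_1\frac{(C_d\ell e^\ell\delta)^p}{p!} .\tag{4.2}$$

The union $Y$ of a chain is a seed, connected by links after time $a$. By Lemma 4.3(c) we may assume $\lambda(Y,\omega\setminus Y)\le K$, at an arbitrarily small cost. By (2.1), what remains is the integral of $\mathbb E[\lambda\mathbf 1_{\lambda\le K}]$ over a bounded set of chains.

We have $\int\mathbb P(\lambda(z,\omega)>K')\,dz\le\|f_0\|_1/K'$. Thus Lemma 4.3(a),(b), Lemma 3.2(b) and (H1) bound this integral by that of
$$\min\Big(K,\ \prod_{z\in Y}f(a,z)\Big),$$
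up to $O(K/K')+o(1)$. We let $K'\to\infty$.

Parametrize each candidate by a tree, using Lemma 3.1(a). The product of $f(a)$ over its particles is at most $e^\ell h_b(\theta)+o(1)$ in measure. As the integrand is at most $K$, we may replace $h_b$ by $\tilde h_b$ with an arbitrarily small error. Now integrate $C_p,\dots,C_1$ in turn. By (3.2), the flux of $C_i$ into the spheres of $C_{i-1}$ at time $s$ is at most $C_d\ell e^\ell(k(s)+O(\varepsilon))$. The ordering of the times gives (4.2).

*Chains determine trajectories.* Consider the truncated dynamics of a configuration $\zeta$, in which some particles may also be killed, together with their current clusters, at prescribed times. Call a candidate $C\subset\zeta$ *intact at $s$* if, before time $s$, none of its particles has been removed or has touched an outside particle.

This holds exactly when both of the following hold:

- no member of $C$ is killed before $s$;
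- no candidate $C'\subset\zeta\setminus C$ that first touches $C$ at a time $s'<s$ is intact at $s'$ in $\zeta\setminus C$.

Indeed, $C$ has no influence on the rest before its first outside contact. This recursion explores chains.

For $z\in\omega^L$, let $U(z)$ be the union of the chains in $\omega^L$ of length at most $p$ with $z\in C_0$. Suppose none has length $p$ and $U(z)$ contains no killed particle. Then the recursion terminates inside $U(z)$, and the trajectory of $z$ is the same as in $\Psi(U(z))$.

Now regard $\Psi(\omega)$ as a dynamics on $\omega^L$ with killing: a cluster is killed when it touches a cluster containing an irregular particle. Each irregular particle accounts for at most $2\ell$ killed particles.

*Choice of parameters.* Pass to a subsequence along which the quantities in (4.2) converge, for all integers $\ell,L,p$. Their limits increase with $L$ and are bounded. Choose $p$ so that the bound in (4.2) is less than $\eta$. Next choose $L_0$ so that, for every $L\ge L_0$, all but $\eta\mu$ chains of length at most $p$ in $\omega^L$ lie in $\omega^{L_0}$. Finally choose $L$ so large that all but $\eta\mu$ labels are regular and, by Lemma 4.2(a), all but $\eta\mu$ of those chains in $\omega^{L_0}$ avoid the killed particles.

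Then $\Psi(U(z))$ gives the correct trajectory and block for all but $(3\ell+1)\eta\mu$ labels. By (H3) and Lemma 4.2(a), the set $U(z)$ is given by a local function, with arbitrarily few further exceptions. ∎

### 4.5. The limit of the truncated dynamics

For a realized tree and a window $V$, let $\iota_V(\theta)$ be the indicator that its paths touch no particle of $\Psi(\omega)$ at times in $V$. Replace the trajectories of $\Psi(\omega)$ by the local ones of Lemma 4.4. This gives a local function with window $V$. All these trajectories have speed at most $\sqrt\ell$. So by (V1) the replacement changes nothing, for any $V$, outside a set of measure $O(\eta)$.

For realized trees with $m(\theta)\le\ell$, set
$$\Lambda_r^K(\theta)=\iota_{[a,r]}(\theta)\prod_i\lambda^K(z_i^\varepsilon(a),\omega).$$
Set $\Lambda_r^K=0$ for other trees. Let $\mu g^\varepsilon(s)$ be the intensity of the particles present in $\Psi(\omega)$ at time $s$.

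**Lemma 4.5.** *For $r\in[a,b]$,*
$$e(r):=\limsup_{K\to\infty}\limsup_{\varepsilon\to0}\int m\,(h_r-\mathbb E\Lambda_r^K)_+\,d\theta\le2e_\ell,$$
*and $\limsup_\varepsilon\int m\,(f-g^\varepsilon)_+(r)\,dz\le e(r)$.*

*Proof.* By (2.1), the clusters present at time $r$ with tree $\theta$ have density $\mu\,\mathbb E[\lambda(Y^\varepsilon(\theta),\omega)\,\iota_{[a,r]}]$. By Lemma 4.3(b), this expectation is at least $\mathbb E\Lambda_r^K-o(1)$ in measure. The first identity in (3.1) and continuity of translations in $L^1$ give the second assertion. Since $\int mg^\varepsilon\le\int mf_0=\int mf(r)$, it follows that also
$$\limsup_\varepsilon\int m\,(g^\varepsilon-f)_+(r)\,dz\le e(r).\tag{4.3}$$

Define the flux
$$\nu_g^\varepsilon(x,v)=\iint g(x+\varepsilon\sigma,w)\,((v-w)\cdot\sigma)_+\,d\sigma\,dw .$$
For an interval $I$, put
$$\alpha_I=\sum_i\int_I\nu_f(s,z_i^0(s))\,ds,\qquad\beta_I=\sum_i\int_I\nu^\varepsilon_{(g^\varepsilon-f)_+}(s,z_i^\varepsilon(s))\,ds .$$
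The expected number of entries of particles into the $\varepsilon$-balls around the paths of $\theta$ during $I$ is $\sum_i\int_I\nu^\varepsilon_{g^\varepsilon}(s,z_i^\varepsilon(s))\,ds$. Overlap at the start of $I$ has measure $O(\varepsilon)$. Hence, in measure,
$$\mathbb E\iota_I\ge1-\alpha_I-\beta_I-o(1).$$

Split $[a,r]$ into intervals so short that $\alpha_I\le c_d\ell\int_Ik\le\frac12$. Then $1-\alpha_I-\beta_I\ge(1-\alpha_I)(1-2\beta_I)$. Lemma 3.2(b) gives, in measure on $\{m\le\ell\}$,
$$\mathbb E\Lambda_r^K\ge\prod_i\mathbb E\lambda^K(z_i^\varepsilon(a),\omega)\cdot\prod_I(1-\alpha_I)\cdot(1-2\beta_{[a,r]})_+-o(1).$$
Use Lemma 4.3(d), and then let the mesh tend to zero. We obtain
$$e(r)\le e_\ell+\limsup_\varepsilon\int_{m\le\ell}m\,h_r\min(1,2\beta_{[a,r]})\,d\theta .$$
Here we may replace $h_r$ by $\tilde h_r$. By (3.2) and (4.3),
$$e(r)\le e_\ell+C_d\delta\sup_se(s).$$
This proves the lemma if $C_d\delta\le\frac12$. ∎

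### 4.6. Blocks cannot be aimed at

An *$M$-family* is a family of at most $M$ Lipschitz paths, defined on subintervals of $[a,b]$, whose speeds sum to at most $M$ at each time.

**Lemma 4.6.** *For every $\eta>0$ and all large $\ell$ there is, for small $\varepsilon$, a function $\chi(C,\omega)\in[0,1]$, vanishing unless $C$ is a block of $\omega\cup C$, such that*
$$\mathbb E\sum_{C\subset\omega}m(C)\,\chi(C,\omega\setminus C)\ge\mathbb Em(\omega)-\eta\mu.\tag{4.4}$$
*Moreover, for almost every $\omega$, every $M$ and every $M$-family $\Gamma$,*
$$\mu\int m(Y)\,\lambda(Y,\omega)\,\chi(Y,\omega)\,\mathbf 1_{\{Y\text{ touches }\Gamma\}}\,\mathrm DY\le\frac M4,\tag{4.5}$$
*where $Y$ follows its isolated evolution.*

The family $\Gamma$ may depend on $\omega$ in any way, and the constant $\frac14$ does not depend on $\eta$.

*Proof.* By (3.1) and Lemma 4.5, for large $\ell$ we can choose $K$ and $\tilde h_b$ such that, for small $\varepsilon$,
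$$\int m\min(\tilde h_b,\mathbb E\Lambda_b^K)\,d\theta\ge\int mf_0\,dz-\frac\eta2.\tag{4.6}$$
We work with realized trees in the support of $\tilde h_b$. Put $\Lambda=\lambda(Y^\varepsilon(\theta),\omega)\,\iota_{[a,b]}$.

In the product $\iota_V\prod_i\lambda^K(z_i^\varepsilon(a),\omega)$, replace each factor by a local approximation with the same bounds. Call the result $u_V$, and let $u=u_{[a,b]}$. We can arrange that $u=\Lambda_b^K\le\Lambda$ outside a set of arbitrarily small measure. Put $\varphi=\min(1,\tilde h_b/\mathbb Eu)$.

Split $[a,b]$ into equal intervals $J$ of length between $\varepsilon$ and $2\varepsilon$. For a small $\tau>0$, let $V_J$ be $[a,b]$ with the $\tau$-neighborhood of $J$ removed. The function $u_{V_J}$ is local with window $[0,a-\tau]\cup V_J$, which is at distance at least $\tau$ from $J$. By (V5),
$$u\le u_{V_J},\qquad\varphi\,\mathbb Eu_{V_J}\le\tilde h_b+O(\tau).$$

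Let $R$ range over the cubes of side $3\varepsilon$ concentric with the cells of $\varepsilon\mathbb Z^d$. Define
$$Z_{J,R}=\varepsilon^{-d}\int m\,\varphi\,u_{V_J}\,\mathbf 1_{\{\text{some }x_i^\varepsilon\text{ visits }R\text{ during }J\}}\,d\theta .$$
A path that visits $R$ either stays in the $\varepsilon$-neighborhood $R'$ of $R$ throughout $J$, or travels a distance $\varepsilon$ inside $R'$. So the indicator is at most $\varepsilon^{-1}\sum_i\int_J\langle v_i\rangle\mathbf 1_{R'}(x_i^\varepsilon)\,ds$. By (3.2),
$$\mathbb EZ_{J,R}\le C_d\,\varepsilon^{-1}\int_Jk+O(\tau).$$

Only $O(\varepsilon^{-d-1})$ of the $Z_{J,R}$ are nonzero. By Lemma 3.2(c) with $q$ large, the event
$$\mathcal G=\{Z_{J,R}\le\mathbb EZ_{J,R}+\tau\ \text{ for all }J,R\}$$
has probability tending to one.

During each $J$, an $M$-family meets at most $C_dM$ cells. Therefore, on $\mathcal G$,
$$\mu\int m\,\varphi u\,\mathbf 1_{\{\theta\text{ touches }\Gamma\}}\,d\theta\le C_dM\sum_J\varepsilon\max_RZ_{J,R}\le C_d'M\big(\delta+O(\tau)\big).$$
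We fix $\delta$ so that $C_d'\delta\le\frac18$. For small $\tau$ the right side is then at most $M/4$.

Let $\hat u=\mathbb E[\mathbf 1_{\mathcal G}\varphi u\mid\omega]$. Define $\chi$ by $\lambda\chi=\min(\Lambda,\hat u)$ on our trees, and by $\chi=0$ elsewhere and where $\lambda=0$. Then (4.5) holds. By Jensen's inequality,
$$\mathbb E\int m\min(\Lambda,\hat u)\,d\theta\ge\mathbb E\int m\min(\Lambda,\mathbf 1_{\mathcal G}\varphi u)\,d\theta .$$
The right side is arbitrarily close to the left side of (4.6). Now (2.1) and $\mathbb Em(\omega)\le\mu\int mf_0$ give (4.4). ∎

### 4.7. Forward in time: proof of (H1)–(H3)

The true evolution on $[a,b]$ can be recovered from the blocks. Start with the set of particles that belong to no block, and evolve it in isolation. Whenever it touches a block, add that block to it. Blocks do not touch one another, so this produces the true dynamics.

Let $B(\omega)$ be the final set and $\Gamma(\omega)$ its true trajectories. Then $\Gamma(\omega)$ is an $m(B(\omega))$-family. The blocks outside $B$ are true clusters.

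Suppose a block $C$ is added at time $s$. Until time $s$, the construction for $\omega\setminus C$ is identical. Hence $C$ touches $\Gamma(\omega\setminus C)$. By (4.4), (2.1) and (4.5),
$$\mathbb Em(B)\le\eta\mu+\mathbb E\sum_Cm(C)\,\chi(C,\omega\setminus C)\,\mathbf 1_{\{C\text{ touches }\Gamma(\omega\setminus C)\}}\le\eta\mu+\tfrac14\,\mathbb Em(B).$$
Thus
$$\mathbb Em(B)\le2\eta\mu.\tag{4.7}$$

Every cluster of weight greater than $\ell$ lies in $B$, which proves (H2) at time $b$.

Outside $B$ the two dynamics agree, so Lemma 4.5 gives
$$\limsup_\varepsilon\int\big(f(b)-F_1^\varepsilon(b)\big)_+\le2e_\ell+2\eta .$$
As $\int F_1^\varepsilon(b)\le\int f(b)$, this proves (H1).

Outside $B$, the history at time $b$ consists of a block and the histories of its members at time $a$. So Lemma 4.4 and (H3) at time $a$ give (H3) at time $b$.

### 4.8. Backward in time: proof of (H4)

Lemma 4.2 is now available at time $b$. We first bound the number of absorptions during $[a,b]$.

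*Seeds made of test lines.* Fix a bounded $L$-connected tuple $S$ and $Y\subset S^{[L]}$. Run the procedure from $b$ to $a$, stopping as soon as the weight of the moving system exceeds $n$. Let $M(\omega)$ be the minimum of $n$ and its final weight. The paths travelled form an $M(\omega)$-family.

If a cluster $C$ is absorbed, deleting $C$ from $\omega$ does not change the procedure up to that absorption. So (2.1) and (4.5) give
$$\mathbb E\sum_{C\text{ absorbed}}m(C)\,\chi(C,\omega\setminus C)\le\tfrac14\,\mathbb EM .$$
Let $P_0$ be the probability that some absorbed cluster has $\chi<\frac12$. Off that event, $M\le m(Y)+2\sum m\chi$. Hence $\mathbb EM\le m(Y)+\frac12\mathbb EM+nP_0$, and
$$\mathbb P(M=n)\le\frac{2m(Y)}n+2P_0.\tag{4.8}$$

By (4.4) and (4.7), the clusters with $\chi<\frac12$ contain at most $4\eta\mu$ particles on average. For fixed $n$, Lemma 4.2 shows that $\limsup_\varepsilon\int P_0\,\mathrm DS\to0$ as $\eta\to0$.

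Let $\mathcal E_n(S,\omega)$ be the event that some $Y\subset S^{[L]}$ leads to more than $n$ absorptions in $[a,b]$. We have proved
$$\lim_{n\to\infty}\limsup_{\varepsilon\to0}\int\mathbb P(\mathcal E_n(S,\omega))\,\mathrm DS=0,\tag{4.9}$$
the integral being over any bounded set of $L$-connected tuples.

*General seeds.* Given a seed at time $b$, replace its gas particles by their entire clusters, taken at time $a$. This gives an $L'$-seed $S'$ at time $a$. After item 1 of the procedure, the moving system is a subset of $S'^{[L']}$. The clusters it can absorb are those of $\omega\setminus S'^g$.

By Lemma 4.3(c), we may assume $\lambda(S'^g,\omega\setminus S'^g)\le K$. By (2.1) and Mecke's formula for $\Pi^*$, the expected number of these seeds with more than $n$ absorptions is at most
$$O(K\mu)\int\mathbb P(\mathcal E_n(S,\omega))\,\mathrm DS,$$
with $L'$ in place of $L$. By (4.9) this is at most $\eta\mu$ for large $n$.

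By Lemma 4.2(b), we may also assume that the absorbed particles are $L''$-regular. At time $a$, they and $S'$ then form a seed from which the moving system is derived. Each such seed comes from boundedly many original ones. So (H4) at time $a$ bounds the remaining absorptions. This completes the proof of Proposition 4.1. ∎

## 5. Proof of Theorem 2.3

By Lemma 2.1, $F_1^\varepsilon(0,z)$ is $f_0(z)$ times the probability that no particle lies within $\varepsilon$ of $x$. The complementary probability is at most
$$\mu\int_{|y-x|\le\varepsilon}\int f_0(y,w)\,dw\,dy .$$
This is $O(\varepsilon)$ for almost every $x$, by Lebesgue's differentiation theorem. So (H1) holds at time zero, and $\mathbb E|\Pi\setminus\omega_0|=o(\mu)$. The other three hypotheses are then immediate at time zero.

Given $t\in[0,T]$, choose finitely many steps ending at $t$. This is possible because $k$ is integrable. By Proposition 4.1, every sequence $\varepsilon\to0$ has a subsequence along which (H1)–(H4) hold at time $t$.

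Apply Lemma 4.3 and Lemma 3.2(b) with $a=t$ and Lebesgue measure. In measure,
$$F_n^\varepsilon(t,z_1,\dots,z_n)=\mathbb E\lambda_t(Y,\omega_t)\ge\prod_i\mathbb E\lambda_t^K(z_i,\omega_t)-o(1).$$
By Lemma 4.3(d) and dominated convergence, $\int(f(t)^{\otimes n}-F_n^\varepsilon(t))_+\to0$. On the other hand, $\omega_0\subset\Pi$ gives
$$\int F_n^\varepsilon(t)\le\|f_0\|_1^n=\int f(t)^{\otimes n}.$$
Hence $F_n^\varepsilon(t)\to f(t)^{\otimes n}$ in $L^1$. The original sequence was arbitrary, so the theorem follows. ∎

## 6. Proof of Theorem 2.4

**Case (a).** Let $\mathcal T_t$ denote free transport. We use Proposition 3.1 of [CDP], in the following form. There is $r\in[0,1)$ such that, for $\kappa_0>\kappa_1>0$,
$$\Big\|\,\|Q^+(\mathcal T_tg,\mathcal T_th)\|_{\kappa_1}\Big\|_{L^2_t}\lesssim\big(1+(\kappa_0-\kappa_1)^{-r/2}\big)\|g\|_{\kappa_0}\|h\|_{\kappa_0}.\tag{6.1}$$

On an interval $[a,a+\tau]$ with $\tau\le\min(1,\kappa/4)$, put $\kappa(t)=\kappa/2-(t-a)$ and
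$$\|g\|_{\mathcal X}=\|g(a)\|_{\kappa/2}+\int_a^{a+\tau}\|(\partial_t+v\cdot\nabla_x)g\|_{\kappa(t)}\,dt .$$
Both $f$ and $mf$ are bounded in $\mathcal X$, uniformly in $a$.

By Duhamel's formula, an element of $\mathcal X$ is a superposition of free solutions started at various times. For two of these, let $t'$ be the later starting time. As in Section 4 of [CDP], apply (6.1) and the Cauchy–Schwarz inequality on each dyadic range of $t-t'$. Summing gives
$$\int_a^{a+\tau}\|Q^+(g,h)\|_{\kappa(t)}\,dt\lesssim\tau^{(1-r)/2}\|g\|_{\mathcal X}\|h\|_{\mathcal X}.$$
So for small $\tau$, independent of $a$, the positive operator
$$\mathcal Kg(t)=\int_a^t\mathcal T_{t-s}\big(Q^+(g,f)+Q^+(f,g)\big)(s)\,ds$$
is a contraction of $\mathcal X$.

Let $g_0(t)=\mathcal T_{t-a}(mf(a))$ and $G=\sum_{n\ge0}\mathcal K^ng_0$. Then $G\ge0$ satisfies the inequality in (2.2). Since $\langle v\rangle^2\le\langle v'\rangle^2+\langle w'\rangle^2$, we have $mf\le g_0+\mathcal K(mf)$. Iterating gives $mf\le G$.

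It remains to bound $k$. Let $\rho(t)=\int\langle v\rangle\mathcal T_tg\,dv$, and take the Fourier transform in $x$. Plancherel's theorem in the component of $v$ parallel to $\xi$, and the Cauchy–Schwarz inequality in the others, give
$$\int_{\mathbb R}|\hat\rho(t,\xi)|^2dt\lesssim|\xi|^{-1}\int\langle v\rangle^{d+2}|\hat g(\xi,v)|^2dv .$$
Thus, on bounded time intervals, $\rho$ is controlled in $L^2_tH_x^{\alpha+1/2}\subset L^2_tL^\infty_x$. By superposition, $\|k\|_{L^2_t}\lesssim\|G\|_{\mathcal X}$.

**Case (b).** Put $p=q-2$ and $\phi=\langle v\rangle^{-p}$. Choose $q_d\ge d+3$ so that $q>q_d$ implies
$$I_p:=\int_{\mathbb R^{d-1}}(1+|u|^{3-d})\langle u\rangle^{-p}\,du<c_d .$$
For $d=3$ we have $I_p=4\pi/(p-2)$ and $c_3=\pi$, so we may take $q_3=8$.

Carleman's change of variables gives
$$\big(Q^+(\phi,f)+Q^+(f,\phi)\big)(v)=\iint f(v+y)\,\phi(v+u)\,\big(|y|^{3-d}+|u|^{3-d}\big)\,\delta_0(y\cdot u)\,dy\,du .$$
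Write $w=v+y$, and fix a small $\rho>0$.

Suppose first that $|v|\ge1/\rho$ and $|w|\le\rho|v|$. For $u\perp y$,
$$|v+u|^2=|v|^2+|u|^2+2w\cdot u\ge(1-\rho)(|v|^2+|u|^2).$$
The integral in $u$ is therefore at most $(1+O(\rho))I_p|v|^{1-p}\le c_d|v-w|\phi(v)$. This region contributes at most $\nu_f\phi$.

In the remaining region, $f(w)\lesssim(\langle v\rangle+|y|)^{-q}$. Integrating first over $y\perp u$ bounds its contribution by a multiple of
$$\int\phi(v+u)\big(|u|^{-1}\langle v\rangle^{2-q}+|u|^{2-d}\langle v\rangle^{d-1-q}\big)\,du\lesssim\langle v\rangle^{1-q}\le\phi(v).$$

Hence $Q^+(\phi,f)+Q^+(f,\phi)\le(\nu_f+A')\phi$ for a constant $A'$. The function $G=Ae^{A't}\phi$ satisfies Definition 2.2, since $p>d+1$. ∎

## Appendix A. Proof of Lemma 3.1

(a) Consider the lines carrying the paths $z_i^0$. We show by induction that, for almost every tree, they meet only at the prescribed collision points. Cut the tree at its last collision, at time $s$ and position $x$. For almost every $s$, no other line of the two subtrees passes through $x$ at time $s$.

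A meeting between lines of different subtrees at a time other than $s$ is destroyed by almost every boost of one subtree fixing $(s,x)$. An unprescribed meeting at time $s$ is destroyed by almost every rotation of one subtree about $x$. Finally, given $s$ and either subtree, each outgoing velocity has an absolutely continuous law. So the two new lines almost surely miss the lines of that subtree away from $(s,x)$.

By continuity, almost every tree is realized for small $\varepsilon$. A realized tree can be read off from its evolution, which gives injectivity. At each collision, the relative translation $\xi$ of the two groups being joined satisfies
$$d\xi=\varepsilon^{d-1}((v_{i_l}-v_{j_l})\cdot\sigma_l)_+\,ds_l\,d\sigma_l .$$
This gives $\mathrm DY=d\theta$.

Any other connected evolution has a first collision inside an already connected group. That group comes from a tree that is not realized. Dominated convergence and (V1) show that these evolutions have measure $o(1)$.

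(b) Cutting at the last collision gives
$$d\theta=\tfrac12\,d\theta'd\theta''\sum_{i\in\theta',\,j\in\theta''}\delta_0\big(x_i^0(s)-x_j^0(s)\big)\,((v_i-v_j)\cdot\sigma)_+\,ds\,d\sigma .$$
Thus $h_r\,d\theta$ evolves in $r$ by two mechanisms. A tree is lost at rate $\sum_i\nu_f(z_i)$. Two trees merge when two of their particles collide, at the Boltzmann rate.

Let $g_\ell(r)$ and $G_\ell(r)$ be the two integrals in (3.1) with $s=r$, restricted to $m(\theta)\le\ell$. On this set the loss rates are integrable in time. Both parts of a merged tree have weight at most $\ell-1$, and $g_0=G_0=0$. Separating the collisions of the marked particle from those of the others gives
$$\mathcal Dg_\ell\le Q^+(g_{\ell-1},g_{\ell-1})+\int_{m\le\ell}\sum_i\delta_{z_i}\sum_{j\ne i}(\nu_{g_{\ell-1}}-\nu_f)(z_j)\,h_r\,d\theta .$$
By induction, $g_\ell\le f$. Weights add in a merger, so the same computation gives
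$$\mathcal DG_\ell\le Q^+(G_{\ell-1},f)+Q^+(f,G_{\ell-1})+\int_{m\le\ell-1}\sum_i\delta_{z_i}\sum_{j\ne i}\nu_{G_{\ell-1}}(z_j)\,h_r\,d\theta .$$

Let $\psi(r)=\big(1-c_d\int_a^rk\big)^{-1}\le2$, so that $\psi'=c_dk\psi^2$. Suppose $G_{\ell-1}\le\psi G$. Since $\sum_j\langle v_j\rangle\le m(\theta)$, the last integral is at most $c_dk\psi G_{\ell-1}\le\psi'G$. By (2.2), $\mathcal DG_\ell\le\mathcal D(\psi G)$. Hence $G_\ell\le\psi G$ for every $\ell$.

Now fix $s$, and let $H_r$ be the second integral in (3.1), restricted to $m\le\ell$. For $r\ge s$ the same computation gives $\partial_rH_r\le c_dk\psi H_r=(\psi'/\psi)H_r$. Therefore $H_r\le\psi(r)G(s)\le2G(s)$.

Let $g_\infty,G_\infty$ be the increasing limits of $g_\ell,G_\ell$. The bound on $G_\infty$ justifies passing to the limit in the balance of total weight:
$$\int mg_\infty(r)=\int mf(a)-\int_a^r\!\!\int G_\infty\,\nu_{f-g_\infty}.$$
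Since $f$ conserves weight and the collision kernel is symmetric,
$$\int m(f-g_\infty)(r)\le2c_d\int_a^rk(s)\int m(f-g_\infty)(s)\,ds .$$
Gronwall's lemma gives $g_\infty=f$. Finally, the continuous functions $r\mapsto\int_{m\le\ell}mh_r\,d\theta$ increase to a constant. Dini's theorem gives $e_\ell\to0$. ∎

## Appendix B. Proof of Lemma 3.2

(a) Suppose the conclusion fails for $A,A'$. We may assume, after increasing $L$, that they are disjoint. Indeed, if they intersect, enlarge $A$ to the components of $A\cup A'$ that it meets. Then cut $A'$ just before its first piece lying in the enlarged set. So $\{z_i\}\cup A$ and $\{z_j\}\cup A'$ are linked in $[0,a]$.

For Lebesgue measure, this link costs $O(\mu^{-1})$ by (V1).

For $\mathrm DY$, let $P\ni z_i$ and $P'\ni z_j$ be the two parts that are united when $z_i$ and $z_j$ are first joined in the assembly of $Y$. Outside measure $O(\tau+\varepsilon)$, their link occurs after time $a+\tau$. The rigid set $P'\cup A'$ then has two links with $P\cup A$, at times at least $\tau$ apart. By (V2), this has measure $O(\tau^{-d}\mu^{-1})$. Let $\varepsilon\to0$ and then $\tau\to0$.

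(b) We first show that the neighborhoods of $Y$ for two non-overlapping windows are disjoint with probability $1-o(1)$. Suppose sets attached in the two windows intersect. Replace their pieces by the components of their union. Let $P$ be the first component in one sequence that also occurs in the other.

The predecessors of $P$ in the two sequences are disjoint, and $P$ has a link in each window. By (V5), outside probability $O(\tau+\varepsilon)$ these links are at least $\tau$ apart. Then (V2) gives probability $O(\tau^{-d}\mu^{-1})$. Together with (a), this shows that the neighborhoods of all the factors are pairwise disjoint, outside measure $o(1)$.

Take independent copies $\Pi^1,\Pi^2,\dots$ of $\Pi$, one for each factor. Given their union $\hat\Pi$, its points carry independent uniform colors. The preceding estimates also hold for $\hat\Pi$, and each factor depends only on the colors in its neighborhood in $\hat\Pi$.

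When these neighborhoods are disjoint, exchange colors $1$ and $i$ in the $i$-th neighborhood, for every $i$. This preserves the law. It turns the product evaluated at $\Pi^1$ into the product whose $i$-th factor is evaluated at $\Pi^i$. This proves (b).

(c) Let $\varsigma=\varepsilon^{-d}\mathbf 1_{\mathcal P}\,\mathrm DY$, which has mass $O(1)$. With independent copies $\Pi^0,\dots,\Pi^{2q}$, the moment equals
$$\int\mathbb E\prod_{i=1}^{2q}\big(u(Y_i,\Pi^0)-u(Y_i,\Pi^i)\big)\,\prod_i\varsigma(dY_i).$$
Suppose the neighborhood of some $Y_i$ in $\hat\Pi$ is disjoint from all the others. Exchanging colors $0$ and $i$ there changes the sign of the product, so this event contributes zero.

Otherwise there are sets $A_i$ of bounded size, attached to the $Y_i$, each intersecting another. At least $q$ of them intersect a set of smaller index, or at least $q$ intersect a set of larger index. By symmetry, consider the first case. Apply Mecke's formula, and sum over the finitely many patterns of common points.

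Fix the points of $A_1,\dots,A_{i-1}$, and integrate over $Y_i$ and the new points of $A_i$. By (V1) the result is $O(1)$.

If $A_i$ contains a fixed point, consider its first piece $P$ containing one. The set formed by $Y_i$ and the earlier pieces can be moved rigidly. It must pass within $O(\varepsilon)$ of $y$ at time $s_0$. It must also be linked with $P$ at a time at least $\tau$ away from $s_0$. By (3.3), summed over $O(\varepsilon^{-1})$ link times, these two conditions have measure $O(\varepsilon^{2d-1})$. With the normalization $\varepsilon^{-d}$, the integral is now $O(\mu^{-1})$.

Integrating in decreasing order of $i$ gives $O(\mu^{-q})$. ∎

## References

[Al] R. K. Alexander, *The infinite hard sphere system*, Ph.D. thesis, Berkeley, 1975.

[BGSS1] T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Cluster expansion for a dilute hard sphere gas dynamics*, arXiv:2205.04110.

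[BGSS2] T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma)*, arXiv:2602.04407.

[BFK] D. Burago, S. Ferleger, A. Kononenko, *Uniform estimates on the number of collisions in semi-dispersing billiards*, Ann. of Math. 147 (1998).

[CDP] T. Chen, R. Denlinger, N. Pavlović, *Local well-posedness for Boltzmann's equation and the Boltzmann hierarchy via Wigner transform*, Comm. Math. Phys. 368 (2019).

[DHM1] Y. Deng, Z. Hani, X. Ma, *Long time derivation of the Boltzmann equation from hard sphere dynamics*, arXiv:2408.07818.

[DHM2] Y. Deng, Z. Hani, X. Ma, *Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory*, arXiv:2503.01800.

[DJW] Y. Deng, N. Jiang, Y. Wu, *Long time derivation of the Boltzmann equation from dynamics of short-range potentials*, arXiv:2611.20208.

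[ES] B. Efron, C. Stein, *The jackknife estimate of variance*, Ann. Statist. 9 (1981).

[GST] I. Gallagher, L. Saint-Raymond, B. Texier, *From Newton to Boltzmann: hard spheres and short-range potentials*, arXiv:1208.5753.

[Ge] H.-O. Georgii, *Canonical and grand canonical Gibbs states for continuum systems*, Comm. Math. Phys. 48 (1976).

[GK] H.-O. Georgii, T. Küneth, *Stochastic comparison of point random fields*, J. Appl. Probab. 34 (1997).

[IP] R. Illner, M. Pulvirenti, *Global validity of the Boltzmann equation for two- and three-dimensional rare gas in vacuum: erratum and improved result*, Comm. Math. Phys. 121 (1989).

[La] O. E. Lanford, *Time evolution of large classical systems*, Lecture Notes in Physics 38, Springer, 1975.

[MT] K. Matthies, F. Theil, *Validity and failure of the Boltzmann approximation of kinetic annihilation*, J. Nonlinear Sci. 20 (2010).

[NZ] X. X. Nguyen, H. Zessin, *Integral and differential characterizations of the Gibbs process*, Math. Nachr. 88 (1979).

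[OAI] OpenAI, *The Boltzmann–Grad limit for stable radial potentials on regular kinetic intervals*, preprint, github.com/openai/math, 2026.

[PSW] R. I. A. Patterson, S. Simonella, W. Wagner, *Kinetic theory of cluster dynamics*, arXiv:1601.05838.

[PY] M. D. Penrose, J. E. Yukich, *Limit theory for random sequential packing and deposition*, Ann. Appl. Probab. 12 (2002).

[Qi] C. Qi, *Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability*, arXiv:2610.31570.

[We] D. Weitz, *Counting independent sets up to the tree threshold*, Proc. STOC, 2006.
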